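\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Wass}{\mathrm{Wass}_\infty}
\newcommand{\len}{\mathrm{Len}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\mi}{\mathrm{mid}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Error estimate for min-max optimal matching]{A nearly optimal error estimate for min-max optimal matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the min-max optimal matching cost of $L^2$ uniform points in a square of side $L$ up to an additive error that tends to zero. The cost equals $(\frac43a^*\ln L)^{3/4}$ up to $\ln^{-1/4}L$ times a power of $\ln\ln L$, where $a^*$ is the constant governing the maximal action of curves in a Brownian potential. Previously only the leading order was known. Two-sided bounds show that $\ln^{-1/4}L$ is the true scale of the right tail. The proof uses the maximal action as a corrector in a dynamic programming inequality, and rests on its Lipschitz dependence on affine deformations of the noise.
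\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $N=L^2$ be an integer, let $\lambda$ be the Lebesgue measure on $Q_L:=[0,L]^2$, and let $\mu:=\sum_{i=1}^N\delta_{X_i}$ with $X_i$ independent and uniform in $Q_L$. The min-max matching cost is
\begin{align*}
\Wass(\mu,\lambda):=\inf\big\{\sup\nolimits_{(x,y)\in\mathrm{spt}\,\pi}|x-y|~\big|~\mbox{$\pi$ couples $\mu$ and $\lambda$}\big\}.
\end{align*}

Its size is dictated by a $(1+1)$-dimensional problem. For a planar white noise $\xi$ and a function $h$ on an interval, put
\begin{align*}
W(h):=\int dx\int_0^{h(x)}dy~\xi,\qquad D(h):=\frac12\int dx\,(h')^2 .
\end{align*}
Let $A_n$ be the maximum of $(W-D)(h)/n$ over all continuous $h:[0,n]\to\mathbb{R}$ that vanish at $0$ and $n$ and are affine between consecutive integers.

\begin{theoremA}[Otto--Palmieri {\cite[Theorem 1]{OP}}]
There are $a^*,C\in(0,\infty)$ such that $\E\exp\big((|A_n-a^*\ln n|/C)^{3/2}\big)\le e$ for all $n\in2^{\mathbb N}$.
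\end{theoremA}

Cheng, Otto, Palmieri and Wachtel \cite[Theorem 1]{COPW} proved that
\begin{align}\label{old}
\E\Wass(\mu,\lambda)=(1+o(1))\,m_L,\quad\mbox{where}\quad m_L:=\big(\tfrac43a^*\ln L\big)^{3/4}.
\end{align}
We show that the difference of the two sides tends to zero, and that the cost itself, not only its mean, is this close to $m_L$.

\begin{theorem}\label{T:1}
For $L$ large enough,
\begin{align*}
\E^{1/2}\big|\Wass(\mu,\lambda)-m_L\big|^2\le\frac{(\ln\ln L)^{50}}{\ln^{1/4}L}.
\end{align*}
\end{theorem}

This follows from tail estimates, which also identify $\ln^{-1/4}L$ as the correct scale.

\begin{theorem}\label{T:2}
Let $Z_L:=(\Wass(\mu,\lambda)-m_L)\ln^{1/4}L$ and $t_L:=(\ln\ln L)^{48}$. There is a universal $C$ such that, for $L$ large enough,
\begin{align}
\PP(Z_L\le-t_L)&\le L^{-8},\label{tail1}\\
\PP(Z_L\ge t)&\le\exp\big(-t^{3/2}/(\ln\ln L)^{14}\big)+L^{-8}&&\mbox{for}~t_L\le t\le\ln L,\label{tail2}\\
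\PP(Z_L\ge t)&\ge\exp(-Ct^{3/2})&&\mbox{for}~t_L\le t\le\ln^{1/2}L.\label{tail3}
\end{align}
\end{theorem}

Multiplying $L$ by a constant changes $m_L$ by an amount of order $\ln^{-1/4}L$. This is therefore the best precision one can expect without resolving the microscopic structure, as observed in \cite[Section 1.2]{COP}. We reach it only up to powers of $\ln\ln L$, which we have not optimized. We do not decide whether the mean contains a term of order $(\ln\ln L)\ln^{-1/4}L$, and we prove no lower bound of the expected order on the variance.

\subsection{Heuristic derivation}
The proof has three ingredients.

\medskip

\emph{(i) A scale-dependent line tension.} By duality, the cost is roughly the least $R$ such that $(\mu-\lambda)(\Sigma)$ is at most $R$ times the perimeter of $\Sigma$, for all $\Sigma$. Suppose that, after optimizing over all wiggles below scale $\ell$, a boundary costs $\sigma(\ell)$ per unit length, starting from $\sigma(0)=R$. Further deflections have slope $\sigma^{-2/3}$. By Theorem A they gain $a^*\sigma^{-1/3}$ per unit length and per unit of $\ln\ell$. Hence $k:=\sigma^{4/3}$ decreases at rate $\frac43a^*$ in $\ln\ell$, and the critical $R$ is the one for which $k$ runs out at $\ell\approx L$. This picture, due to \cite{OP,COP}, gives $R\approx m_L$.

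\medskip

\emph{(ii) A corrector.} If the scales are grouped into blocks, each cut between blocks costs an error of order one in $k$, while linearizing over $j$ scales costs $j^2/k$. This is too much for Theorem~\ref{T:1}, so we make no cuts. We attach to each segment the centered maximum of $W-D$ over \emph{all} finer scales, computed in a frame adapted to the segment. This corrector satisfies an exact identity when the segment is split in two. The main error is that the two halves inherit frames which differ from their own by $O(1/k)$. White noise tested against a fixed curve is only H\"older-$\frac12$ in the frame, but we show that the maximum is essentially Lipschitz (Proposition~\ref{P:lip}). Up to powers of $\ln\ln L$, the errors then add up to $\sum_k1/k\approx\ln\ln L$.

\medskip

\emph{(iii) From perimeter to area enlargement.} We can afford to move all points only by about $\ln^{-1/4}L$, so the smoothed empirical measure is far from uniform. We show instead that a set violating the dual constraint has a boundary that is flat on average. For such a set, area enlargement and perimeter agree to the required precision.

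\subsection{Extension to grid matching and almost sure convergence}
The original problem of Leighton and Shor matches the $X_i$ to the centers $Y_i$ of the unit squares of $Q_L$, for integer $L$.

\begin{corollary}\label{C:1}
We have $\E\min_\pi\max_i|X_i-Y_{\pi(i)}|=m_L+O(1)$, where $\pi$ runs over permutations. Moreover $\Wass(\mu,\lambda)/m_L\to1$ almost surely, for any coupling of the samples of different sizes $N$.
\end{corollary}

We do not treat the matching of two random samples.

\section{Motivation and context}

The order $\ln^{3/4}L$ is due to Leighton and Shor \cite{LS}. Talagrand \cite[Section 4.7]{T} explained it through chaining. The same exponent governs the correlation length of the random-field Ising model, by work of Ding and Wirth \cite{DW}. The refinement of curves by triangles and the use of winding numbers come from these works.

\medskip

The prefactor was identified in a recent series of papers. Ried and Wagner \cite{RW} proved large-scale flatness of the optimal curves. The linearized action was analyzed in \cite{OPW,OP}. Cheng, Otto and Palmieri \cite{COP} connected it to the maximal ratio $I_L$ of white noise to length among polygons. Finally, \cite{COPW} reduced the matching problem to that ratio.

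The best quantitative results we know of are in \cite[Section 1.2]{COP} and concern the Gaussian quantity $I_L$. They are $\E I_L=m_L+O(\ln^{3/4-\eta}L)$ for all $\eta<\frac1{12}$, and $\mathrm{Var}^{1/2}I_L\lesssim(\ln\ln L)\ln^{-1/4}L$. The reduction in \cite{COPW} has an error of order at least $\ln^{1/2}L$, so the variance bound does not pass to the matching cost. The authors of \cite{COP} also ask whether their exponential bound on the right tail of $I_L$ is sharp. We do not study $I_L$, but for the matching cost Theorem~\ref{T:2} gives the exponent $\frac32$ instead.

\medskip

For finite exponents $p$, the order of the cost is $\ln^{1/2}L$ \cite{AKT}. The prefactor was found for $p=2$ in \cite{AST}, and for every finite $p$ on the torus in \cite{AGGT}. For $p=2$, the relative error was reduced to $\ln\ln L/\ln L$ in \cite{GHO}, and finer expansions are in \cite{Xu}. Theorem~\ref{T:1} is the counterpart of \cite{GHO} for $p=\infty$.

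\medskip

Of the works on the prefactor, our proof uses only Theorem A as an input. From \cite{COPW} we borrow the combination of Strassen's theorem with the coarea formula, and the device of laying rows end to end in the KMT coupling. Allowing an additive error in the Sudakov--Fernique inequality is in the spirit of Chatterjee \cite{Ch}.

\section{Proof}

Throughout, $L$ is large and
\begin{align*}
K:=\ln L,\qquad\omega:=\ln K .
\end{align*}
Constants in $\lesssim$, $\sim$, $O(\cdot)$ and $C$ are universal, while $C_c$ depends on $c$. An event holds \emph{with high probability} (w.h.p.) if, for every $p$, its probability is at least $1-K^{-p}$ once $L$ is large. The threshold for $L$ may depend on $p$ and on auxiliary exponents such as $c$. This notion survives intersections of $K^{C_c}$ events. The standard tools (T1)--(T5) are stated in the appendix.

\subsection{The linear action with free breakpoints}
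Let $\cH$ be the set of continuous, piecewise affine $h:[0,1]\to\mathbb R$ with $h(0)=h(1)=0$. Write $\#h$ for the number of pieces. Write $w_h$ for the signed indicator of the region between the axis and the graph, so that $W(h)=\xi(w_h)$.

A \emph{frame} is an orientation-preserving affine bijection $\psi$ of the plane. It defines a white noise $\xi_\psi(f):=(\det\psi)^{-1/2}\xi(f\circ\psi^{-1})$. For $r>0$ let $E_r(h):=D(h)+r\,\#h$ and
\begin{align*}
G_r(\psi):=\sup_{h\in\cH}\big(\xi_\psi(w_h)-E_r(h)\big),\qquad\hat G_r(\psi):=G_r(\psi)-a^*\ln\tfrac1r .
\end{align*}
Let $\cH_H:=\{D(h)\le H,\ \#h\le HL^4\}$, and let $G^\circ_r$, $\hat G_r^\circ$ be the same quantities with $\cH$ replaced by $\cH_{K^2}$. We use the versions of $\xi_\psi(w_h)$ that are continuous on each $\cH_H$.

Let $h_z$ be the tent with $h_z(\frac12)=z$. The frames inherited by its two sides are
\begin{align*}
\psi^z_-(x,y):=\psi\big(\tfrac x2,xz+\tfrac y2\big),\qquad\psi^z_+(x,y):=\psi\big(\tfrac{1+x}2,(1-x)z+\tfrac y2\big),
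\end{align*}
and we set
\begin{align*}
B(z):=\xi_\psi(w_{h_z})-2z^2+\tfrac12\hat G_{2r}(\psi^z_-)+\tfrac12\hat G_{2r}(\psi^z_+).
\end{align*}

Fix $r_0\in[L^{-3},L^{-1/2}]$; all estimates are uniform in $r_0$. Given an exponent $c$, call $(\psi,r)$ \emph{moderate} if $r/r_0$, $r_0/r$ and the coefficients of $\psi$ and $\psi^{-1}$ are bounded by $K^c$.

\begin{lemma}\label{L:1}
For every $c$, w.h.p.\ the following hold for all moderate $(\psi,r)$ and $(\psi',r')$.
\begin{enumerate}
\item[(i)] If $\xi_\psi(w_h)-E_r(h)\ge-1$, then $E_r(h)\le K^2$. In particular $G_r(\psi)=G^\circ_r(\psi)$, and the supremum is attained.
\item[(ii)] $|G_r(\psi)-G_{r'}(\psi')|\le K^{-c}$ if $|\psi-\psi'|+|\ln(r/r')|\le K^{-C_c}$.
\item[(iii)] $|\hat G_r(\psi)|\lesssim\omega$ and $|\hat G_r(\psi)-\hat G_{r'}(\psi)|\lesssim\omega|\ln(r/r')|$.
\item[(iv)] $B(z)\le\hat G_r(\psi)+a^*\ln2$ for all $z$, with equality up to $r$ for some $|z|\le\omega$.
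\item[(v)] Every maximizer satisfies $|h(x)-h(x')|\le\omega^3|x-x'|+K^{-c}$.
\end{enumerate}
\end{lemma}

{\sc Proof.} (i) The variance of $\xi_\psi(w_h-w_{\tilde h})$ is $\|h-\tilde h\|_{L^1}$. For $h\in\cH_H$ with $H\ge1$, the total variation of $w_h$ and the diameter of its support are $O(\sqrt H)$. Hence
\begin{align}\label{frame}
\E\big(\xi_\psi(w_h)-\xi_{\psi'}(w_h)\big)^2\le(KH)^{C_c}|\psi-\psi'|.
\end{align}
By (T5), the entropy of the family of pairs $(\psi,h)$ in the canonical metric is
\begin{align*}
\lesssim\min\{\sqrt H\epsilon^{-2},HL^4\ln(2+H/\epsilon)\}+C_c\ln(2+KH/\epsilon).
\end{align*}
By (T1), the supremum of $\xi_\psi(w_h)$ over this family is $\lesssim H^{1/4}\ln(HL)+H^{3/4}$, outside probability $2e^{-H}$. For $H=2^jK^2$ with $j\ge1$, this is at most $H/4$. So every $h$ with $H/2<E_r(h)\le H$ has action at most $-H/4$.

\smallskip

(ii) By (i), $|G_r-G_{r'}|\lesssim K^2|\ln(r/r')|$ when $r'$ is close to $r$, so we may fix $r=r'$. Consider two copies of $\cH_{K^2}$, carrying $\xi_\psi(w_h)$ and $\xi_{\psi'}(w_h)$. Compare them with two copies carrying $\xi_\psi(w_h)$ and $\xi_\psi(w_h)+\Gamma_0$, where $\Gamma_0$ is an independent Gaussian of variance $K^{C_c}|\psi-\psi'|^{1/2}$. Increments within a copy have the same variance in both processes. By \eqref{frame} and Cauchy--Schwarz, those between the copies are larger in the second process. Apply (T2) with drift $-E_r$ on the first copy and $-E_r-t$ on the second. This gives
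\begin{align*}
\E\big(G^\circ_r(\psi')-G^\circ_r(\psi)-t\big)_+\le\E(\Gamma_0-t)_+\quad\mbox{for all}~t>0.
\end{align*}
Thus $\psi\mapsto G^\circ_r(\psi)$ has sub-Gaussian increments, and chaining in six parameters gives (ii).

\smallskip

(iii) By (ii) and a union bound, it suffices to prove the first estimate for $\psi=\id$ and one $r$. By scaling, the maximum of $W-D$ over functions that are affine on the mesh $1/n$ has the law of $A_n$. With dyadic $n\in(\frac1{2r},\frac1r]$, Theorem A gives $\hat G_r\ge-C\omega$ w.h.p.

Next take dyadic $n\in[K^4/r,2K^4/r)$. If $E_r(h)\le K^2$, the interpolant $\bar h$ on the mesh $1/n$ has $D(\bar h)\le D(h)$, and differs from $h$ on at most $K^2/r$ intervals. Hence
\begin{align*}
\|h-\bar h\|_{L^1}\le n^{-3/2}(2\,\#h\,D(h))^{1/2}\lesssim K^{-4}r.
\end{align*}
The entropy of this class is $\lesssim(K^2/r)\ln(K/\epsilon)$, so (T1) gives $\sup|W(h)-W(\bar h)|\le1$ w.h.p. Theorem A now yields $\hat G_r\le C\omega$.

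For the second estimate, $G_r$ is convex and nonincreasing in $r$, and $G_{r/2}-G_r\lesssim\omega$. Hence $|r\partial_rG_r|\lesssim\omega$.

\smallskip

(iv) Let $z=h(\frac12)$, and let $h_\pm\in\cH$ be the two halves of $h-h_z$, magnified by $2$. Then
\begin{align*}
D(h)&=2z^2+\tfrac12D(h_-)+\tfrac12D(h_+),\\
\xi_\psi(w_h)&=\xi_\psi(w_{h_z})+\tfrac12\xi_{\psi^z_-}(w_{h_-})+\tfrac12\xi_{\psi^z_+}(w_{h_+}),
\end{align*}
and $\#h_-+\#h_+-\#h\in\{0,1\}$. This gives the inequality, and equality up to $r$ at the midpoint value of a maximizer.

If $h$ is within $\frac12$ of the maximum, then $|z|\le K$ by (i). By (T1), w.h.p.\ $|\xi_\psi(w_{h_z})|\le\omega(1+|z|)^{1/2}$ for all such $z$ and all moderate $\psi$. With (iii) we obtain $2z^2\le\omega(1+|z|)^{1/2}+C\omega$, so $|z|\le\omega$.

\smallskip

(v) Let $I$ be a dyadic interval of length at least $K^{-2c-4}$. Subtract from $h|_I$ its chord and magnify by $1/|I|$. The result is within $2r/|I|$ of the maximum for penalty $r/|I|$, in a frame that is moderate for a larger exponent. By the last part of the proof of (iv), the slopes of consecutive dyadic interpolants of $h$ differ by at most $2\omega$. So the finest of these interpolants has slope at most $C_c\omega^2\le\omega^3$. Since $D(h)\le K^2$, it is within $O(K^{-c-1})$ of $h$.
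\qed

\subsection{Lipschitz dependence on the frame}
Let $S_{\alpha,\beta}(x,y):=(x+\alpha y,(1+\beta)y)$. The following is the key estimate. Its constant is a power of $\ln K$, although $G_r$ collects contributions from about $K$ scales.

\begin{proposition}\label{P:lip}
For every $c$, w.h.p., for all moderate $(\psi,r)$ and all $|\alpha|,|\beta|\le\frac12$,
\begin{align*}
|G_r(\psi S_{\alpha,\beta})-G_r(\psi)|\le\omega^{16}\big(|\alpha|+|\beta|+K^{-2}\big).
\end{align*}
\end{proposition}

{\sc Proof.} Put $s:=K^{-2}$ and $\Lambda:=\omega^3$. Fix $r$ and $S=S_{\alpha,\beta}$ with $|\alpha|+|\beta|\le s$ and $\alpha\beta=0$. We show that w.h.p.
\begin{align}\label{goal}
G_r(S)\le G_r(\id)+2t,\qquad t:=\begin{cases}Cs\Lambda^4&\mbox{if}~\alpha=0,\\ Cs\Lambda^5&\mbox{if}~\beta=0.\end{cases}
\end{align}
By Lemma~\ref{L:1}(ii) and a union bound, this extends uniformly to the pairs $(\psi S,\psi)$. Writing a general $S_{\alpha,\beta}^{\pm1}$ as a product of $O(1+(|\alpha|+|\beta|)/s)$ small steps then proves the proposition. The case $\alpha=0$ of \eqref{goal} is proved first. It gives, w.h.p.\ and uniformly,
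\begin{align}\label{dil}
|G_r(\psi S_{0,\beta})-G_r(\psi)|\lesssim\Lambda^4(|\beta|+s),
\end{align}
which we use in the case $\beta=0$.

Given the exponent $p$ of the desired failure probability, take $c$ large and set
\begin{align*}
\kappa:=K^{-c},\qquad\rho:=1/\lceil\kappa^{-3}\rceil,\qquad\nu:=\rho^2 .
\end{align*}
Let $\cR$ be the set of $h\in\cH_{K^2}$ with $|h(x)-h(x')|\le\Lambda|x-x'|+\nu^3$ for all $x,x'$. By Lemma~\ref{L:1}(v), $G_r(S)$ is attained in $\cR$ w.h.p.

\medskip

\emph{Step 1: deforming the coarse part of a curve.} Let $I_i:=[(i-1)\rho,i\rho]$. To $h\in\cR$ we assign a \emph{label} $q\in\cH$. It is affine on each $I_i$, and for $0<i<1/\rho$ its value $q(i\rho)$ is the mean of $h$ over $I_i$, rounded down to $\nu\mathbb Z$. There are at most $\exp(C_c\omega/\rho)$ labels, and
\begin{align}\label{label}
|q'|\le3\Lambda,\qquad|h-q|\lesssim\Lambda\rho,\qquad\|q-\tilde q\|_{L^1}\le\|h-\tilde h\|_{L^1}+\nu .
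\end{align}
Define $g\in\cH$ by
\begin{align*}
g(\tau(x)):=h(x)+\beta q(x),\qquad\tau(x):=x+\alpha q(x).
\end{align*}
The map $\tau$ is a bijection of $[0,1]$, with slope $\theta_i=1+O(s\Lambda)$ on $I_i$. Put $J_i:=\tau(I_i)$. We have $|g(x)-g(x')|\le2\Lambda|x-x'|+\nu^3$ and $D(g)\le2K^2$.

The curves $x\mapsto(\tau(x),g(\tau(x)))$ and $x\mapsto S(x,h(x))$ have length $O(K)$ and stay within $O(s\Lambda\rho)$ of each other. The area swept by the linear homotopy between them bounds the difference of their winding numbers, so
\begin{align}\label{swept}
\|w_g-w_h\circ S^{-1}\|_{L^1}\le\rho .
\end{align}

\medskip

\emph{Step 2: three frequency bands.} Split $\xi$ according to whether the modulus of the vertical frequency lies in $[0,1/\kappa]$, $[1/\kappa,1/\nu]$ or $[1/\nu,\infty)$. This gives $W=W^\lo+W^\mi+W^\hi$ with independent summands, each white in $x$. A subscript $J$ restricts the $x$-integral to $J$. The increment $W_J^\bullet(g)-W_J^\bullet(\tilde g)$ has variance $\int_J\phi_\bullet(g-\tilde g)$, where
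\begin{align*}
\phi_\bullet(y):=\frac2\pi\int_{\rm band}\frac{1-\cos\eta y}{\eta^2}\,d\eta .
\end{align*}
These three functions add up to $|y|$, and
\begin{align}\label{phi}
\begin{aligned}
&\phi_\hi\le2\nu,&&\phi_\mi+\phi_\hi\sim\min\{|y|,\kappa\},\\
&\phi_\lo+\phi_\mi\le y^2/\nu,\qquad&&\phi_\lo\lesssim\phi_\mi\quad\mbox{for}~|y|\le\kappa .
\end{aligned}
\end{align}
With $\delta:=s\Lambda^2$, define two Gaussian processes on $\cR$:
\begin{align*}
X(h)&:=\xi_S(w_h),\\
Y(h)&:=(1+\beta)^{-1/2}W^\lo(g)+(1+\delta)^{1/2}W^\mi(g)+\sum\nolimits_i\theta_i^{-1/2}W^\hi_{J_i}(g).
\end{align*}

\medskip

\emph{Step 3: comparison of $X$ and $Y$.} Let $f:=h-\tilde h$ and $F:=g-\tilde g$. The increment of $X$ has variance $\|f\|_{L^1}$. We claim that the variance $v$ of the increment of $Y$ satisfies
\begin{align}\label{incr}
v\ge\|f\|_{L^1}\quad\mbox{if}~q=\tilde q,\qquad v\ge\|f\|_{L^1}-C\nu\quad\mbox{in general}.
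\end{align}
If $q=\tilde q$, then $F\circ\tau=f$ and $|f|\le\kappa$. Therefore
\begin{align*}
v=\int\big(\tau'(1+\beta)^{-1}\phi_\lo+\tau'(1+\delta)\phi_\mi+\phi_\hi\big)(f)\ge\|f\|_{L^1},
\end{align*}
by the last item of \eqref{phi} and because $\delta\gg s\Lambda$.

In general, we drop the independent high band and obtain from \eqref{phi}
\begin{align}\label{vlow}
v\ge\frac{\|F\|_{L^1}}{1+\beta}+\frac\delta C\int\min\{|F|,\kappa\}-C\nu .
\end{align}
Suppose first that $|F|\le\kappa$ everywhere. Comparing $\tilde g$ at $\tau(x)$ and at $\tilde\tau(x)$ gives $|F\circ\tau|\ge|f|-3s\Lambda|q-\tilde q|-\nu$. By \eqref{label}, $\|F\|_{L^1}\ge(1-Cs\Lambda)\|f\|_{L^1}-C\nu$. The loss is absorbed by the second term of \eqref{vlow}.

Otherwise $|F|\ge\kappa/2$ on an interval of length $\gtrsim\kappa/\Lambda$. The second term of \eqref{vlow} is then $\gtrsim s\Lambda\kappa^2\gg\rho$, while \eqref{swept} gives $\|F\|_{L^1}\ge(1+\beta)\|f\|_{L^1}-2\rho$. This proves \eqref{incr}.

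Next, \eqref{swept} and \eqref{phi} show that $X(h)$ and $Y(h)$ both differ from $(1+\beta)^{-1/2}W(g)$ by variables of variance $O(\kappa)$. All variances involved are $O(K)$. So, for $h_0\in\cH_{K^2}$,
\begin{align}\label{cross}
\E(W(h_0)-X(h))^2\le\E(W(h_0)-Y(h))^2+C\sqrt{K\kappa}.
\end{align}

Take independent centered Gaussians $\Gamma_0$, of variance $C\sqrt{K\kappa}$, and $\Gamma_q$, of variance $C\nu$, one for each label. On the disjoint union $\cH_{K^2}\sqcup\cR$, compare the process $(W,X)$ with $(W,Y+\Gamma_0+\Gamma_q)$, using the drift $(-E_r,-E_r-t)$. By \eqref{incr} and \eqref{cross}, (T2) applies. Write $\bar X:=\sup_\cR(X-E_r)$ and $\bar Y:=\sup_\cR(Y-E_r)$. Subtracting $\E G_r^\circ(\id)$ from both sides gives
\begin{align}\label{SF}
\E\big(\bar X-G^\circ_r(\id)-t\big)_+\le\E\big(\bar Y-G^\circ_r(\id)-t\big)_++C(K\kappa)^{1/4}+C_c\sqrt{\rho\omega}.
\end{align}

By (T1), as in Lemma~\ref{L:1}(i), $\bar Y$ and $G^\circ_r(\id)$ have second moments at most $K^{C_c}$. We show below that
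\begin{align}\label{path}
\bar Y\le G_r(\id)+t\quad\mbox{w.h.p.}
\end{align}
For $c$ large, the right-hand side of \eqref{SF} is then at most $K^{-p-3}$. Markov's inequality gives \eqref{goal}.

\medskip

\emph{Step 4: the two lower bands are small.} Let $J$ be $[0,1]$ or one of the $K^{C_c}$ possible intervals $J_i$, and let $g_J$ be the chord of $g$ over $J$. We claim that w.h.p., for all $h\in\cR$,
\begin{align}\label{bands}
|W^\bullet_J(g)-W^\bullet_J(g_J)|\le\Lambda^2|J|\quad\mbox{for}~\bullet\in\{\lo,\mi\},\qquad|W^\hi_J(g_J)|\le|J|.
\end{align}
The second estimate concerns a two-parameter family of variance at most $2\nu|J|$, and follows from (T1).

For the first, the variance is $O(\Lambda|J|^2)$. A sup-norm distance $\epsilon$ corresponds to a canonical distance $\lesssim\min\{\sqrt{\epsilon|J|},\epsilon/\sqrt\nu\}$. For $\nu^3\lesssim\epsilon\le\Lambda|J|$, the sup-norm entropy is $\lesssim\Lambda|J|/\epsilon+C_c\omega$ by (T5). Each of these $C_c\omega$ dyadic values of $\epsilon$ contributes at most $C_c\sqrt{\Lambda\omega}\,|J|$ to Dudley's integral. For smaller $\epsilon$ the entropy is $\lesssim K/\epsilon$, and the total contribution is $\lesssim\sqrt K\nu\le|J|$. So (T1) gives \eqref{bands}.

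\medskip

\emph{Step 5: proof of \eqref{path}.} Let $\bar g$ interpolate $g$ at the endpoints of the $J_i$. By \eqref{bands},
\begin{align*}
Y(h)=W(\bar g)+\sum\nolimits_i\theta_i^{-1/2}\big(W_{J_i}(g)-W_{J_i}(\bar g)\big)+O(s\Lambda^4).
\end{align*}
Since $|\int h'q'|\lesssim\Lambda^2$ and $|\bar g'|\lesssim\Lambda$,
\begin{align*}
D(h)=\sum\nolimits_i\theta_iD_{J_i}(g)+O(s\Lambda^2)=D(\bar g)+\sum\nolimits_i\theta_iD_{J_i}(g-\bar g)+O(s\Lambda^3).
\end{align*}
Finally, $\sum_i\#(g|_{J_i})\le\#h+1/\rho$, and $r/\rho\le s$.

Let $\psi_i$ be the frame that maps $[0,1]\times\{0\}$ onto the graph of $\bar g$ over $J_i$ and multiplies vertical vectors by $|J_i|=\theta_i\rho$. Write $g-\bar g$ on $J_i$ as $\rho$ times a function in $\cH$ of the rescaled variable. This shows that
\begin{align*}
\theta_i^{-1/2}\big(W_{J_i}(g)-W_{J_i}(\bar g)\big)-\theta_iD_{J_i}(g-\bar g)-r\,\#(g|_{J_i})\le\rho\,G_{r/\rho}\big(\psi_iS_{0,1/\theta_i-1}\big).
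\end{align*}
If $\alpha=0$, then $\theta_i=1$ and the right-hand side is $|J_i|G_{r/|J_i|}(\psi_i)$. If $\beta=0$, then by \eqref{dil} and Lemma~\ref{L:1}(iii) it equals
\begin{align*}
|J_i|G_{r/|J_i|}(\psi_i)+(\rho-|J_i|)\,a^*\ln\tfrac1r+O(s\Lambda^5\rho).
\end{align*}
The middle terms sum to zero. In both cases,
\begin{align*}
Y(h)-E_r(h)\le(W-D)(\bar g)+\sum\nolimits_i|J_i|G_{r/|J_i|}(\psi_i)+t .
\end{align*}
Concatenating the maximizers on the $J_i$ shows that the right-hand side is at most $G_r(\id)+t$.
\qed

\subsection{The discrepancy of triangles}\label{SS:tri}
Fix four nested square grids in $Q_L$, with meshes within a factor $2$ of $K^{-1/4}$, $1$, $K^{1/2}$ and $K^5$. We call their cells \emph{fine}, \emph{unit}, \emph{coarse} and \emph{large}. A point $X_i$ is \emph{crowded} if its unit cell contains more than $\omega$ points.

Let $\mu_0$ arise from $\mu$ by spreading every point uniformly over its fine cell, so that
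\begin{align}\label{mu0}
\Wass(\mu,\mu_0)\lesssim K^{-1/4}.
\end{align}
Let $\mu_1$ be defined in the same way, except that crowded points are spread over their coarse cells. Put $\zeta_j:=\mu_j-\lambda$. We extend the points and these measures to the plane by reflection in the sides of $Q_L$.

From now on, all segments are oriented, and either lie in $Q_L$ or are shorter than $\sqrt L$. A set of \emph{bad} segments is \emph{sparse} if it has two properties. First, none of them is shorter than $K^{-10}$. Second, for every $\ell$, the initial points of the bad segments with length in $[\ell,2\ell]$ that lie in any one disc of radius $K^{31}\ell$ can be covered by $O(K^{23})$ discs of radius $\ell$.

Sparse sets arise as follows. For $\ell\in L2^{\mathbb Z}\cap[K^{-11},L]$, suppose that each square of the grid of mesh $\ell$ in $Q_L$ is good w.h.p. Suppose also that this depends only on a white noise or Poisson process within distance $K^{11}\ell$. Call a segment of length at least $K^{-10}$ bad if, for one such $\ell$, its length is in $[\ell,2\ell)$ and it starts in a bad square or a reflection of one. The squares split into $O(K^{22})$ independent classes. Among $O(K^{62})$ given squares, one class contains $K$ or more bad ones with probability at most $K^{-K}$. By a union bound,
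\begin{align}\label{sparse}
\PP(\mbox{the bad segments are sparse})\ge1-L^{-20}.
\end{align}

\begin{lemma}\label{L:2}
There are a coupling of $\mu$ and $\xi$ and an event $\Omega_0$ of probability at least $1-L^{-10}$ on which the following hold, for $j\in\{0,1\}$ and all triangles $T$ of diameter $\ell\le2L$.
\begin{enumerate}
\item[(i)] Every disc of radius $K^5$ contains $O(K)$ crowded points, and $|\zeta_j|$ has density at most $K^2$.
\item[(ii)] $|\zeta_j(T)|\lesssim\sqrt{K|T|}+K+K^{-4}\ell$ and $|\zeta_1(T)|\lesssim\omega\sqrt K\,\ell$.
\item[(iii)] $|\zeta_j(T)-\xi(T)|\le K^{-3}\ell$ if $T\subset Q_L$ and $K^{20}\le\ell\le4LK^{-20}$.
\item[(iv)] If $T$ is isosceles, with base of length $\ell\ge K^{-10}$ and height $y$, and its base lies outside a certain sparse set, then
\begin{align*}
|\zeta_1(T)|\lesssim\omega\sqrt{\ell y}+\omega^2\min\{1,K^{1/4}y\}+K^{-3}\ell .
\end{align*}
\item[(v)] Given $x\in[\omega^2,K^2]$, outside a further event of probability $e^{-x}$, we have $|\zeta_1(T)|\lesssim(x+\ln(2L/\ell))^{1/2}\ell$ whenever $T\subset Q_L$ and $\ell\ge\sqrt L$.
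\end{enumerate}
\end{lemma}

The proof is in the appendix.

\subsection{A dynamic programming inequality}
Let $\zeta$ be a signed measure. For an oriented arc $\gamma$ with chord $e$, let $\zeta(\gamma)$ be the integral against $\zeta$ of the winding number of the loop that follows $e$ and returns along $\gamma$.

A \emph{split} of a segment $e$ of length $\ell$ replaces it by the two other sides $e_-,e_+$ of an isosceles triangle $T$ with base $e$. We write $\ell'$ for their length. We count $T$ positively if it lies to the left of $e$, and negatively otherwise. The split is \emph{tame} if the height of $T$ is at most $\omega^{-2}\ell$, and \emph{wild} otherwise.

A \emph{profile} is a locally Lipschitz function $k$ on $(0,\infty)$ with $\omega^{30}\le k\lesssim K$ and $0\le-\ell k'(\ell)\le\omega^5$. We say that it \emph{decays fast} where $-\ell k'(\ell)=\omega^5\min\{1,K^{10}\ell\}$. We write $\sigma:=k^{3/4}$ and $u(\ell):=\ell k(\ell)^{-1/4}$.

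The frame of the segment $e$ from $a$ to $a+v$ is
\begin{align*}
\psi_e(x,y):=a+xv+y\,k(|v|)^{-1/2}v^\perp ,
\end{align*}
where $\perp$ is the counterclockwise rotation by a right angle. Thus $\det\psi_e=u(|e|)^2$, and the apex of a split is $\psi_e(\frac12,z)$ for some $z\in\mathbb R$.

Put $\ell_-:=K^{20}$ and $\ell_+:=LK^{-20}$. For $\ell_-\le|e|\le\ell_+$, the \emph{corrector} $Z(e)$ is $\hat G^\circ_{1/(L|e|)}(\psi_e)$, truncated to $[-\omega^2,\omega^2]$. For other lengths $Z(e):=0$. Finally, set
\begin{align}\label{U}
\begin{aligned}
U(e)&:=-\sigma(|e|)|e|+u(|e|)Z(e),\\
\Delta&:=\zeta(T)+U(e_-)+U(e_+)-U(e).
\end{aligned}
\end{align}
For a tame split, let $b:=(k(\ell')-k(\ell))/\ln(\ell/\ell')$ be the mean rate of decay. Below, $k$ and $u$ without an argument are evaluated at $\ell$.

\begin{lemma}\label{L:3}
On an event $\Omega\subset\Omega_0$ of probability at least $1-L^{-9}$, there is a sparse set of bad segments with the following properties, for every profile and all tame splits of the other segments with $T\subset Q_L$.
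\begin{enumerate}
\item[(i)] Let $\zeta=\zeta_1$, and let $k\gtrsim K$ or $\ell\ge K$. Suppose that the profile decays fast on $[\ell/2,\ell]$, or that $\ell\ge1$ and $|z|\ge\omega^3$. Then
\begin{align}\label{super}
\Delta\le0,\quad\mbox{and}\quad\Delta\le-K^{-2}\ell\quad\mbox{if}~\ell\ge K^{-10}.
\end{align}
\item[(ii)] Let $\zeta\in\{\zeta_0,\zeta_1\}$ and $2\ell_-\le\ell\le\ell_+$. Then
\begin{align*}
\Delta/u\le(a^*-\tfrac34b)\ln2+C\omega^{22}/k\quad\mbox{for all}~|z|\le\omega^3 .
\end{align*}
If $e$ is at distance at least $\ell/2$ from $\partial Q_L$, then
\begin{align*}
\Delta/u\ge(a^*-\tfrac34b)\ln2-C\omega^{22}/k\quad\mbox{for some}~|z|\le\omega .
\end{align*}
\end{enumerate}
Part (i) uses only that $|Z|\le\omega^2$, that $Z$ vanishes on segments shorter than $1$, that $\zeta$ has density $O(K^2)$, and the bound of Lemma~\ref{L:2}(iv).
\end{lemma}

{\sc Proof.} The height of $T$ is $|z|\ell k^{-1/2}$, and $2\ell'=\ell(1+4z^2/k)^{1/2}$.

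(i) For a tame split, $2\ell'\sigma(\ell')-\ell\sigma(\ell)\ge(z^2+b/4)u$. If $\ell\ge K^{-10}$, Lemma~\ref{L:2}(iv) gives $|\zeta(T)|\lesssim\omega^2(1+|z|)u$. Here we used $K^{1/4}\ell k^{-1/2}\lesssim u$ if $k\gtrsim K$, and $u\ge1$ if $\ell\ge K$. Hence
\begin{align*}
\Delta/u\le C\omega^4-z^2/2-b/4 .
\end{align*}
This is at most $-1$, because $b\ge\omega^5/2$ or $|z|\ge\omega^3$. If $\ell<K^{-10}$, then $|\zeta(T)|\lesssim K^2\ell^2$ while $\sigma(\ell')-\sigma(\ell)\ge K^9\ell$, so $\Delta\le0$.

\smallskip

(ii) Consider a grid square of side $\bar\ell\in[\ell_-,\ell_+]$, rescaled to the unit square, and put $r_0:=1/(L\bar\ell)$. Call it good if Lemma~\ref{L:1}(iii),(iv) and Proposition~\ref{P:lip} hold with $G^\circ$ in place of $G$ in the following range: frames with coefficients at most $100$ and determinant at least $1/K$, penalties within a factor $100$ of $r_0$, and $|z|\le\omega^3$. This holds w.h.p., and depends only on $\xi$ within distance $K^2\bar\ell$. By \eqref{sparse}, the resulting bad segments are sparse. We add to them those of Lemma~\ref{L:2}(iv).

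Let $e$ be good, $|z|\le\omega^3$, $\psi:=\psi_e$ and $r:=1/(L\ell)$. The frames $\psi_{e_\pm}$ and $\psi^z_\pm$ agree on the horizontal axis. A direct computation gives $\psi_{e_\pm}=\psi^z_\pm S_{\alpha,\beta}$ with
\begin{align*}
|\alpha|=\frac{2|z|}{\sqrt{k\,k(\ell')}},\qquad1+\beta=\Big(\frac k{k(\ell')}\Big)^{1/2}\Big(1+\frac{4z^2}k\Big).
\end{align*}
So $|\alpha|+|\beta|\lesssim\omega^6/k$. Likewise $1/(L\ell')=2r(1+O(\omega^6/k))$. By goodness the truncation in $Z$ is inactive, and
\begin{align*}
Z(e_\pm)=\hat G^\circ_{2r}(\psi^z_\pm)+O(\omega^{22}/k).
\end{align*}
Taylor expansion gives $u(\ell')/u=\frac12+O(\omega^6/k)$ and
\begin{align*}
\big(2\ell'\sigma(\ell')-\ell\sigma(\ell)\big)/u=2z^2+\tfrac34b\ln2+O(\omega^{12}/k).
\end{align*}
By Lemma~\ref{L:2}(iii), $\zeta(T)/u=\xi_\psi(w_{h_z})+O(1/k)$. Altogether,
\begin{align*}
\Delta/u=B(z)-\hat G^\circ_r(\psi)-\tfrac34b\ln2+O(\omega^{22}/k).
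\end{align*}
Both claims now follow from Lemma~\ref{L:1}(iv).
\qed

\medskip

To sum these inequalities we must account for the bad segments. Let $n$ be the integer with $K^{30}\le2^n<2K^{30}$, so that $n\sim\omega$. Consider the descendants of a segment $f$ obtained by exactly $i\le n$ consecutive tame splits. Their lengths are $2^{-i}|f|(1+O(\omega^{-3}))$, and their directions are within $O(\omega^{-1})$ of that of $f$. Their projections onto $f$ therefore do not overlap, and a disc of radius $2^{-i}|f|$ contains the initial points of $O(1)$ of them. For $i=n$, sparsity gives
\begin{align}\label{count}
\mbox{the bad ones among them have total length at most $K^{-6}|f|$.}
\end{align}

\begin{lemma}\label{L:4}
Let $\gamma$ be a simple, piecewise smooth arc with chord $e_0$. Let $\zeta$ have bounded density, and let $U$ be given by \eqref{U} with a profile $k$ and any $Z$ that satisfies $|Z|\le\omega^2$ and vanishes on segments shorter than $1$. Assume that, in the convex hull of $\gamma$,
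\begin{enumerate}
\item[(a)] $|\zeta(T)|\le\omega^{-6}\sigma(\ell)\ell$ for every triangle $T$ of diameter $\ell$;
\item[(b)] \eqref{super} holds for all tame splits of segments outside a sparse set.
\end{enumerate}
Then
\begin{align*}
|\zeta(\gamma)|\le\sigma(0)\len(\gamma)-\tfrac12\sigma(|e_0|)|e_0|.
\end{align*}
If $Z=0$ and no bad segment is longer than $K^{-31}|e_0|$, the factor $\frac12$ can be replaced by $1$.
\end{lemma}

{\sc Proof.} Split $e_0$ at a point where $\gamma$ meets its perpendicular bisector. Repeat with the two sub-arcs, stopping at chords shorter than $\epsilon<1$. The resulting tree is finite, since all its segments have length at least $\epsilon/2$ and $\gamma$ has finite length. As $\epsilon\downarrow0$, the diameters of the final sub-arcs tend to zero uniformly, and so does their total contribution to $\zeta(\gamma)$. Telescoping gives
\begin{align*}
\zeta(\gamma)\le\sigma(0)\len(\gamma)+U(e_0)+\sum\Delta+o(1).
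\end{align*}

For a profile we have $0\le-\ell\sigma'/\sigma\le\omega^{-6}$ and $u|Z|\le\omega^{-6}\sigma\ell$. In a wild split $2\ell'\ge(1+\omega^{-4})\ell$. With (a), this gives
\begin{align*}
\Delta&\le-C^{-1}\omega^{-4}\sigma(\ell')\ell'&&\mbox{for every wild split,}\\
\Delta&\le C\omega^{-6}\sigma(\ell)\ell&&\mbox{for every tame split.}
\end{align*}

Only tame splits of bad segments $e$ can have $\Delta>0$. Assign to each of them the cost $C\omega^{-6}\sigma(|e|)|e|+K^{-4}|e|\le K|e|$.

If the $n$ splits directly above $e$ exist and are tame, charge this cost to the $n$-th ancestor $f$ of $e$. By \eqref{count}, $f$ receives at most $K^{-5}|f|$ in total. This is paid by \eqref{super} if $f$ is good, and by the term $K^{-4}|f|$ in the cost of $f$ if it is bad.

Otherwise $e$ is fewer than $n$ tame generations below a segment $f$ that is either the root or a child of a wild split. Charge the cost to this $f$. It receives $O(n\omega^{-6}\sigma(|f|)|f|)=O(\omega^{-5}\sigma(|f|)|f|)$ in total. Unless $f$ is the root, this is paid by the wild split.

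Hence $\sum\Delta\lesssim\omega^{-5}\sigma(|e_0|)|e_0|$. Under the additional hypothesis the root receives nothing, and $\sum\Delta\le0$. Reversing $\gamma$ gives the bound for $-\zeta(\gamma)$.
\qed

\subsection{Upper bound for the perimeter problem}
Let $\mathbb T:=\mathbb R^2/(2L\mathbb Z)^2$. A function or set on $\mathbb T$ is \emph{symmetric} if it is invariant under the reflections in the sides of $Q_L$.

\begin{proposition}\label{P:per}
Let $\omega^{30}\le t\le K$ and $I:=m_L+CtK^{-1/4}$. On $\Omega$, outside an event of probability $\exp(-t^{3/2}\omega^{-13})$,
\begin{align}\label{per}
\Big|\int_{\mathbb T}f\,d\zeta_1\Big|\le I\int_{\mathbb T}|\nabla f|\quad\mbox{for all smooth symmetric $f$.}
\end{align}
\end{proposition}

{\sc Proof.} Let $k=t$ on $[\sqrt2L,\infty)$. Let $k$ decay fast on $(0,2\ell_-]$ and on $[\ell_+/2,\sqrt2L]$, and in between let
\begin{align*}
-\ell k'(\ell)=\tfrac43a^*+\omega^{23}/k(\ell).
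\end{align*}
Then $k(\ell)\ge t+a^*\ln(\sqrt2L/\ell)$ for $1\le\ell\le\sqrt2L$. The fast ranges contribute $O(\omega^6)$ to $k(0)$, and the term $\omega^{23}/k$ contributes $O(\omega^{24})$. Hence $k(0)\le t+\frac43a^*K+C\omega^{24}$, and $\sigma(0)\le I$.

We check the hypotheses of Lemma~\ref{L:4} in $Q_L$. For $\ell\le\sqrt L$ we have $k\gtrsim K$, so (a) follows from Lemma~\ref{L:2}(ii). For $\ell\ge\sqrt L$, it follows from Lemma~\ref{L:2}(v) with $x=t^{3/2}\omega^{-13}$, since $k^{3/2}\ge t^{3/2}+\omega^{15}a^*\ln(\sqrt2L/\ell)$. Hypothesis (b) follows from Lemma~\ref{L:3}(i), except when $2\ell_-\le\ell\le\ell_+$ and $|z|\le\omega^3$. In that case $b\ge\frac43a^*+\omega^{23}/(2k)$, and Lemma~\ref{L:3}(ii) gives $\Delta\le-u/k\le-K^{-2}\ell$.

A regular level set of $f$ meets $Q_L$ in finitely many simple closed curves and simple arcs that join distinct points of $\partial Q_L$. Up to a constant, the indicator of the superlevel set is a signed sum of the indicators of the regions which these curves enclose or cut off. Since $\zeta_1(Q_L)=0$, by the coarea formula it suffices to bound $|\zeta_1|$ of each such region by $I$ times the length of its curve.

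For a closed curve, apply Lemma~\ref{L:4} to two complementary arcs. For an arc $\gamma$ with chord $e_0$, we must add to $\zeta_1(\gamma)$ the measure of the part of $Q_L$ on one side of $e_0$. One of the two sides consists of at most two triangles of diameter at most $2|e_0|$. By (a), it is absorbed by the term $-\frac12\sigma(|e_0|)|e_0|$.
\qed

\subsection{From perimeter to area enlargement}

\begin{proposition}\label{P:enl}
On $\Omega$, if \eqref{per} holds with $I\sim K^{3/4}$, then
\begin{align*}
\Wass(\mu_0,\lambda)\le I+\omega^9K^{-1/4}.
\end{align*}
\end{proposition}

{\sc Proof.} Suppose not, and let $R:=I+\omega^9K^{-1/4}$. By Strassen's theorem \cite{St}, some closed subset of $Q_L$ has Lebesgue measure larger than the $\mu_0$-measure of its closed $R$-neighborhood. Take a finite $\epsilon$-net of this set, with $\epsilon:=K^{-10}$, and reflect it to a symmetric finite set $\mathcal F\subset\mathbb T$. With $d:=\mathrm{dist}(\cdot,\mathcal F)$ and $A^r:=\{d\le r\}$, we get $\lambda(A^\epsilon)>\mu_0(A^R)$.

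For all but finitely many $r$, $\partial A^r$ is a disjoint union of simple closed curves. After increasing $R$ slightly, this holds for $A:=A^R$. Write $P(\cdot)$ for the perimeter, $P:=P(A)>0$, and $\mathbf n$ for the outer normal. Then
\begin{align}\label{viol}
V:=\lambda(A\setminus A^\epsilon)=\int_\epsilon^RP(A^r)\,dr<|\zeta_0(A)|.
\end{align}

Let $\chi_\ell$ be a radial mollifier supported in the disc of radius $\ell$. For a set $A'$ put $P_\ell(A'):=\int|\nabla\chi_\ell*1_{A'}|\le P(A')$, and abbreviate $P_\ell:=P_\ell(A)$. Mollifying the direction of this gradient yields a vector field $v$ with
\begin{align}\label{calib}
P_\ell(A')=\int_{\partial A'}v\cdot\mathbf n,\qquad|v|\le1,\qquad|\nabla v|\lesssim1/\ell .
\end{align}

Cut each boundary curve of $A'$ of length at least $2\ell$ into two or more arcs with lengths in $[\ell,2\ell]$. Keep the shorter curves whole, with chord zero. Let $\exc_\ell(A')$ be the sum over these pieces of length minus chord length. Freezing $v$ on each piece gives
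\begin{align}\label{exc}
\exc_\ell(A')\le P(A')-P_{\bar\ell}(A')+CK^{-2}P(A')\quad\mbox{for}~\bar\ell\ge K^2\ell .
\end{align}

\medskip

\emph{Step 1: the area enlargement controls the excess.} Let $\ell\ge K^5$, and take $v$ from \eqref{calib} for $A'=A$. For $\epsilon\le r\le R$, the divergence theorem gives $\int_{\partial A^r}v\cdot\mathbf n\ge P_\ell-CV/\ell$. By the coarea formula,
\begin{align*}
\int_{A\setminus A^\epsilon}v\cdot\nabla d\ge(R-\epsilon)P_\ell-CRV/\ell .
\end{align*}
Each circular arc of $\partial A$ spans a sector with its center in $\mathcal F$. These sectors lie in the Voronoi cells of their centers, so they do not overlap and $\nabla d$ is radial on them. Integrating over the sectors gives $V\ge RP/3$ and
\begin{align*}
\int_{A\setminus A^\epsilon}(1-v\cdot\nabla d)\ge\frac R3\int_{\partial A}(1-v\cdot\mathbf n)-CRV/\ell .
\end{align*}
Define $\cE_\ell:=V-RP_\ell+K^{-2}V\le2V$. Adding the last two displays yields
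\begin{align}\label{collar}
\tfrac R3(P-P_\ell)+\tfrac12K^{-2}V\le\cE_\ell .
\end{align}
Since $P_\ell(A^r)\ge P_\ell-CV/\ell$, we also have
\begin{align}\label{collar2}
\int_\epsilon^R\big(P(A^r)-P_\ell(A^r)\big)dr\le\cE_\ell .
\end{align}

\medskip

\emph{Step 2: crowded points.} We claim that
\begin{align}\label{crowd}
|\zeta_0(A)-\zeta_1(A)|\lesssim K^{-1/2}\cE_\ell\quad\mbox{for}~\ell\ge K^7 .
\end{align}
Among the points of $\partial A$ whose coarse cell contains a crowded point, choose a maximal $4R$-separated set $x_1,\dots,x_M$. By Lemma~\ref{L:2}(i), the left-hand side of \eqref{crowd} is $O(KM)$.

Let $R/4\le r\le R/2$. Inside the disc of radius $2R$ around $x_i$, both $A^r$ and its complement contain a disc of radius $R/4$. By the relative isoperimetric inequality, $\partial A^r$ has length $\gtrsim R$ there. These $M$ discs are disjoint, and they lie in the $3R$-neighborhood $\mathcal C$ of the crowded points.

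On the other hand, take a piece of $\partial A^r$ of length at most $2K^5$. Its part outside $\mathcal C$ projects onto its whole chord, except for a set of measure $O(KR)$. Summing over the pieces,
\begin{align*}
MR\lesssim\len(\partial A^r\cap\mathcal C)\le\exc_{K^5}(A^r)+CK^{-3}P(A^r).
\end{align*}
Integrating in $r$ and using \eqref{exc}--\eqref{collar2} gives $MR^2\lesssim\cE_\ell$. Since $R^2\sim K^{3/2}$, this proves \eqref{crowd}.

\medskip

\emph{Step 3: small scales.} Let $K^5\le\ell\le e^{60\omega^2}$ and $|\eta|\le\ell$, and put $\zeta:=\zeta_1-\zeta_1(\cdot+\eta)$. We claim that
\begin{align}\label{shift}
|\zeta(A)|\le\tfrac R{50}\exc_{K^{50}\ell}(A)+C\omega^8K^{-1/4}P .
\end{align}
We apply Lemma~\ref{L:4} with $Z=0$ and the profile that has $\sigma(0)=R/100$, decays fast up to $e^{\omega^3}$, and is constant afterwards. Then $k\sim K$ and $\sigma(0)-\sigma\lesssim\omega^8K^{-1/4}$. Hypothesis (a) follows from Lemma~\ref{L:2}(ii).

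By the same estimate, for $\bar\ell\ge K^{10}\ell$,
\begin{align}\label{parall}
|\zeta_1(\Pi)|\lesssim K^{-4}\bar\ell
\end{align}
for every parallelogram $\Pi$ spanned by $\eta$ and a segment of length at most $2\bar\ell$. The value $\zeta(T)$ is a signed sum of three such terms. So $\zeta$ satisfies the bound of Lemma~\ref{L:2}(iv) for every base longer than $K^{10}\ell$. For a shorter base $e$, it does so unless $e$ or $e+\eta$ is bad. By Lemma~\ref{L:3}(i), hypothesis (b) holds with no bad segment longer than $K^{10}\ell$.

Now cut $\partial A$ as in the definition of $\exc_{K^{50}\ell}$. Up to signs, $\zeta(A)$ is the sum of the terms $\zeta(\gamma)$ over the pieces, and of the $\zeta_1$-measures of the parallelograms spanned by $\eta$ and the chords. The parallelograms contribute $O(K^{-4}P)$ by \eqref{parall}.

If an arc $\gamma$ has a chord $e_0$ with $|e_0|\ge\len(\gamma)/2$, the last part of Lemma~\ref{L:4} gives
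\begin{align*}
|\zeta(\gamma)|\le\sigma(0)(\len(\gamma)-|e_0|)+C\omega^8K^{-1/4}\len(\gamma).
\end{align*}
Otherwise, $|\zeta(\gamma)|\le\sigma(0)\len(\gamma)\le2\sigma(0)(\len(\gamma)-|e_0|)$. This last bound also holds for the short closed curves, which we divide into two arcs. This proves \eqref{shift}.

\medskip

\emph{Step 4: iteration.} Average \eqref{shift} over $\eta$ with weight $\chi_\ell$, and apply \eqref{per} to $\chi_\ell*1_A$. With \eqref{viol}, \eqref{exc}, \eqref{crowd} and $P\le3V/R$, we obtain for $\bar\ell:=K^{52}\ell$
\begin{align*}
V\le IP_\ell+\tfrac R{50}(P-P_{\bar\ell})+CK^{-1/2}\cE_{\bar\ell}+C\omega^8K^{-1}V .
\end{align*}
By \eqref{collar}, this implies
\begin{align}\label{iter}
\cE_\ell+(R-I)P_\ell\le\tfrac1{10}\cE_{K^{52}\ell}+C\omega^8K^{-1}V .
\end{align}
Drop the second term on the left, iterate $\lceil\omega\rceil$ times, and use $\cE\le2V$ at the end. This gives $\cE_\ell\lesssim\omega^8K^{-1}V$ for $\ell=K^5$ and for $\ell=K^{57}$. In particular $V\le2RP_{K^5}$. Now \eqref{iter} with $\ell=K^5$ yields $R-I\lesssim\omega^8K^{-1/4}$, a contradiction.
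\qed

\subsection{Lower bound}

\begin{proposition}\label{P:low}
Let $\omega^{30}\le t\le K$ and $\sqrt L\le\ell_0\le\ell_+$. Suppose that $\Omega$ occurs and that some square $\Sigma\subset Q_L$ of side $\ell_0$, at distance at least $\ell_0$ from $\partial Q_L$, satisfies $\xi(\Sigma)\ge10t^{3/4}\ell_0$. Then
\begin{align*}
\Wass(\mu_0,\lambda)\ge\big(t+\tfrac43a^*\ln\ell_0-C\omega^{24}\big)^{3/4}.
\end{align*}
\end{proposition}

{\sc Proof.} Take $\zeta=\zeta_0$. Let $k$ be constant outside $[\ell_-,\ell_0]$, with $k(\ell_0)=t$ and
\begin{align*}
-\ell k'(\ell)=\tfrac43a^*-\omega^{23}/k(\ell)\quad\mbox{on}~[\ell_-,\ell_0].
\end{align*}
Then $k(2\ell_-)\ge t+\frac43a^*\ln\ell_0-C\omega^{24}$, and $k(2\ell_-)\sim K$.

Orient $\partial\Sigma$ clockwise and bisect its sides $n$ times, which gives $4\cdot2^n$ \emph{initial} segments. Then keep splitting every segment of length at least $2\ell_-$, as follows. If it is good, use the split with $|z|\le\omega$ from Lemma~\ref{L:3}(ii), for which $\Delta\ge K^{-2}\ell$. If it is bad, take $z=0$, for which $\Delta\ge-C\omega^2u\ge-\ell$. All splits are tame, so the curve stays within $O(\omega^{-2}\ell_0)$ of $\partial\Sigma$. We end with a closed polygon $\mathcal P$, not necessarily simple, whose edges have lengths in $[\ell_-,2\ell_-)$.

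For each bad segment $e$ that is split after the initial stage, charge $2|e|$ to its $n$-th ancestor $f$. By \eqref{count}, $f$ receives at most $2K^{-6}|f|$. If $f$ is good, its own $\Delta$ pays for this. If $f$ is bad, the spare $|f|$ in its own charge does. The segments of the first $n$ generations, which we only bisected, receive less than $\ell_0$ in total. Hence $\sum\Delta\ge-\ell_0$, where the sum runs over the splits after the initial stage.

Let $w:=1_\Sigma+\sum\pm1_T$, which is minus the winding number of $\mathcal P$. On the initial segments $k\le2t$. Telescoping and Lemma~\ref{L:2}(iii) give
\begin{align*}
\int w\,d\zeta_0+\sum_{e\in\mathcal P}U(e)\ge(10t^{3/4}-1)\ell_0-4\big((2t)^{3/4}+1\big)\ell_0-\ell_0\ge0 .
\end{align*}
Therefore
\begin{align}\label{gain}
\int w\,d\zeta_0\ge\big(\sigma(2\ell_-)-C\omega^2K^{-1/4}\big)\len(\mathcal P).
\end{align}

Let $R:=\Wass(\mu_0,\lambda)$; we may assume $R\le K$. The function $w$ increases only when an edge is crossed from left to right. So if $|x-x'|\le R$, then $w(x')-w(x)$ is at most the number of edges $e$ such that $x$ lies to the left of $e$ and within distance $R$ of it. For each $e$, these points $x$ form a set of area $R|e|+\frac\pi2R^2$. Integrating against an optimal coupling, with $x$ distributed according to $\lambda$, gives
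\begin{align*}
\int w\,d\zeta_0\le\big(R+2K^2/\ell_-\big)\len(\mathcal P).
\end{align*}
Comparison with \eqref{gain} proves the claim.
\qed

\subsection{Proof of Theorems~\ref{T:1} and \ref{T:2} and of Corollary~\ref{C:1}}
By \eqref{mu0}, replacing $\mu$ with $\mu_0$ changes $Z_L$ by $O(1)$. Estimate \eqref{tail2} follows from Propositions~\ref{P:per} and \ref{P:enl}, applied with $t/C$ in place of $t$.

For \eqref{tail1}, use Proposition~\ref{P:low} with $t=\omega^{30}$ and $\ell_0=L\exp(-\omega^{46})$. There are at least $\exp(\omega^{46})$ disjoint admissible squares. Independently, each satisfies the hypothesis with probability at least $\exp(-51\omega^{45})$. So one of them does, outside probability $L^{-9}$, and on $\Omega$ we then have $Z_L\ge-C\omega^{46}$.

For \eqref{tail3}, use Proposition~\ref{P:low} with one square of side $\ell_+$, and with a large multiple of $t$ in place of $t$. The hypothesis has probability at least $\exp(-Ct^{3/2})$. For $t\le\sqrt K$ this is much larger than $\PP(\Omega^c)$. Theorem~\ref{T:2} is proved.

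\medskip

Theorem~\ref{T:1} follows by integrating \eqref{tail1} and \eqref{tail2}. On the event $\{Z_L\le-t_L\}\cup\{Z_L\ge K\}$, which has probability $O(L^{-8})$, we use $0\le\Wass(\mu,\lambda)\le\sqrt2L$.

The first part of Corollary~\ref{C:1} holds because $\Wass(\sum_i\delta_{Y_i},\lambda)\le1$, and because the distance between two sums of $N$ unit masses is attained by a permutation. The second part follows from the Borel--Cantelli lemma, using \eqref{tail1} and \eqref{tail2} with $t=K^{3/4}$.
\qed

\section{Appendix}

We use the following classical facts.

\smallskip

(T1) \emph{Dudley and Borell} \cite{BLM,T}. Let a centered Gaussian process have variances at most $v$, and covering numbers $\mathcal N(\epsilon)$ in its canonical metric. For $x\ge1$, outside probability $2e^{-x}$, the supremum of its modulus is $\lesssim\int_0^{\sqrt v}\sqrt{\ln\mathcal N(\epsilon)}\,d\epsilon+\sqrt{xv}$. If the integral is finite, there is a continuous version. The same chaining bounds apply to the oscillation of a process with sub-Gaussian increments.

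\smallskip

(T2) \emph{Sudakov--Fernique with drift} \cite{V,Ch}. Let $X,Y$ be bounded, separable, centered Gaussian processes with $\E(X_s-X_t)^2\le\E(Y_s-Y_t)^2$ for all $s,t$. Then $\E\sup(X+m)\le\E\sup(Y+m)$ for every bounded deterministic $m$.

\smallskip

(T3) \emph{Bernstein} \cite{BLM}. If $0\le f\le b$, then $|\int f\,d(\mu-\lambda)|\lesssim(xb\int f\,d\lambda)^{1/2}+xb$ outside probability $2e^{-x}$. The same holds if $\mu$ is a Poisson process of unit intensity.

\smallskip

(T4) \emph{Koml\'os--Major--Tusn\'ady} \cite{KMT}. The distribution function $F_N$ of $N$ independent uniform points in $[0,1]$ can be coupled with a Brownian bridge $\mathcal B$ so that, for all $x>0$,
\begin{align*}
\PP\big(\sup\nolimits_t|N(F_N(t)-t)-\sqrt N\mathcal B(t)|>C\ln N+x\big)\le Ce^{-x/C}.
\end{align*}

\smallskip

(T5) \emph{Entropy in the sup norm.} For functions on $[0,1]$ with $h(0)=0$ and $D(h)\le H$, where $H\ge1$, the logarithm of the $\epsilon$-covering number is $\lesssim\sqrt H/\epsilon$ \cite{BS}. If they have at most $j$ affine pieces, it is $\lesssim j\ln(2+H/\epsilon)$, as one sees by rounding breakpoints and values. For $\Lambda$-Lipschitz functions on an interval $J$ that are bounded by $O(\Lambda)$, it is $\lesssim\Lambda|J|/\epsilon+\ln(2+\Lambda/\epsilon)$.

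\medskip

{\sc Proof of Lemma~\ref{L:2}.} Conditioning on the number of points shows that the probability of an event for $\mu$ is at most $CL$ times its probability for the Poisson process. Also, $\zeta_0(T)=\int f\,d(\mu-\lambda)$, where $f$ is obtained by folding $1_T$ into $Q_L$ and averaging over fine cells. Here $\int f\,d\lambda=|T|$, and $f\lesssim\min\{1,K^{1/4}y\}$ if $T$ lies in a strip of width $y$.

\smallskip

(i) If $j$ is a Poisson variable of mean at most $4$, then $\E\exp(20j1_{j>\omega})\le1+K^{-10}$. By Chernoff's bound, $O(K^{10})$ given unit cells contain more than $K$ crowded points with probability $O(L^{-20})$. A union bound proves the first claim, and the density bound follows. Only coarse cells that meet $\partial T$ distinguish $\zeta_1(T)$ from $\zeta_0(T)$, so
\begin{align}\label{01}
|\zeta_1(T)-\zeta_0(T)|\lesssim K+K^{-4}\ell .
\end{align}

\smallskip

(ii) Apply (T3) with $x=CK$ to all triangles with vertices in $L^{-3}\mathbb Z^2$, modulo periodicity. Extend to all triangles by the density bound, and use \eqref{01}. This proves the first estimate, which implies the second for $\ell\ge\sqrt K$. For $\ell\le\sqrt K$, the crowded points contribute a density $O(1)$ to $\mu_1$. The other points contribute $O(\omega\ell^2)$ to $\mu_1(T)$ if $\ell\ge1$, and $O(\omega\sqrt K\ell^2)$ if $\ell\le1$.

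We record a consequence. Moving the vertices of $T$ by at most $K^{-100}\ell$ changes $1_T$ by six thin triangles. By (ii) if $\ell\ge K^5$, and by the density bound otherwise,
\begin{align}\label{round}
\mbox{such a move changes $\zeta_j(T)$ by $O(K^{-4}\ell)$.}
\end{align}

\smallskip

(iii) As in \cite[Lemma 5]{COPW}, lay the rows of large cells end to end, and integrate $\xi$ over the height of the resulting strip. Couple the abscissae of the points to this one-dimensional white noise by (T4), and choose their heights independently and uniformly. Outside probability $L^{-20}$, we have $|\xi(Q_L)|\le KL$, and every run $\Pi$ of consecutive large cells in a row satisfies
\begin{align*}
\big|\zeta_0(\Pi)-\xi(\Pi)+|\Pi|L^{-2}\xi(Q_L)\big|\lesssim K .
\end{align*}
The union $T'$ of the large cells contained in $T$ consists of $O(\ell K^{-5})$ runs, and $|T\setminus T'|\lesssim K^5\ell$. By (T3) and Gaussian tails, outside probability $L^{-20}$,
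\begin{align*}
|\zeta_0(T\setminus T')|+|\xi(T\setminus T')|\lesssim K^3\sqrt\ell+K
\end{align*}
for all $T$ with vertices in $L^{-3}\mathbb Z^2$. For these triangles, in the stated range of $\ell$,
\begin{align*}
|\zeta_0(T)-\xi(T)|\lesssim K^{-4}\ell+K^3\sqrt\ell+K+K\ell^2/L\lesssim K^{-4}\ell .
\end{align*}
Rounding an arbitrary triangle to this lattice changes $\zeta_0(T)$ and $\xi(T)$ by $O(1)$, by the density bound and by (T1). Finally, use \eqref{01}.

\smallskip

(iv) Call a grid square of side $\bar\ell$ bad in either of two cases. The first is that $\bar\ell\le K^5$ and a crowded point lies within distance $10(\bar\ell+\sqrt K)$. The second is that (T3) with $x=\omega^2$ fails for $\zeta_0(T)$, for one of the $K^{O(1)}$ triangles within distance $10\bar\ell$ that have vertices in $K^{-100}\bar\ell\,\mathbb Z^2$. For the Poisson process, a square is good w.h.p., and this depends only on the points within distance $K^{11}\bar\ell$. So \eqref{sparse} applies. For a good square, the estimate follows from \eqref{round}, together with \eqref{01} when $\bar\ell>K^5$.

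\smallskip

(v) For each dyadic $\ell$, there are $K^{O(1)}(L/\ell)^2$ triangles in $Q_L$ of diameter $O(\ell)$ with vertices in $K^{-100}\ell\,\mathbb Z^2$. Apply (T3) to them with parameter $C(x+\ln(2L/\ell))$, which is at most $\ell$. A union bound, \eqref{01} and \eqref{round} complete the proof.
\qed

\end{document}
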